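\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}#1}
\theoremstyle{named}
\newtheorem*{namedtheorem}{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Crystallization in finite free probability and cosine universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Farmer and Rhoades conjectured that the high derivatives of a real entire function of order less than two, with real and regularly distributed zeros, converge to the cosine after rescaling. We prove this under a mild local density condition, without symmetry assumptions, and for even functions we find the necessary and sufficient condition. Cuenca~\cite{C} used the description of differential operators as finite free convolutions to compute global root distributions. We work at the scale of individual roots, and show that the roots of a finite free convolution are locally equally spaced in the bulk, assuming only weak convergence of the inputs to nondegenerate limits. As an application of the method, we prove unconditionally that all but a proportion $e^{-cn}$ of the zeros of the $n$-th derivative of Riemann's $\xi$-function are simple, lie on the critical line, and are almost equally spaced. This improves Conrey's bound $O(n^{-2})$.
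\end{abstract}

\section{Introduction}

\subsection{Preface}

Differentiation tends to even out the gaps between real zeros. Farmer and Rhoades~\cite{FR} conjectured that repeated differentiation evens them out completely: if $f$ is a real entire function of order less than two, with only real zeros and sufficiently regular counting functions, then $f^{(n)}$ converges to the cosine after rescaling. This prediction, also discussed in~\cite{B,F}, is known as \emph{cosine universality}.

Farmer and Rhoades treated functions of order one with regularly spaced zeros. The Riemann $\Xi$-function was treated by Ki~\cite{K}, other $L$-functions by Gunns and Hughes~\cite{GH}, and functions with Poisson zeros by Pemantle and Subramanian~\cite{PS}. The most general result that we know is due to Campbell, O'Rourke and Renfrew~\cite{COR}. Using finite free probability, they proved the conjecture for \emph{even} functions with a regularly varying counting function.

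Finite free probability~\cite{MSS,M,AP} studies convolutions of polynomials of degree $d$ that approximate free convolutions when $d$ is large. One example of their use is the proof of Main Result~III in Cuenca's paper~\cite{C}. There, a differential operator is rewritten as a finite free convolution. The cumulants of this convolution are the Taylor coefficients of the logarithm of the symbol, and the roots are located by passing to the free convolution with the corresponding cumulants. See~\cite{CM,CJ} for later developments. The conclusions concern empirical root distributions, which do not detect individual gaps.

The purpose of this paper is to show that the same free convolution controls the individual gaps. We write the finite free convolution as an integral, and use the free convolution to choose the contour. On that contour, the integrand is largest at two complex conjugate points, and their contributions add up to a cosine. Two-saddle expansions of high derivatives already appear in~\cite{B,PS}, and the use of circles of maximum modulus is classical, see~\cite{H}. What we add is a control of the entire contour that uses only the reality of the zeros.

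\subsection{General setting}

Let $p,q$ be monic polynomials of degree $d$ and let $D=\frac{d}{dx}$. If we write $q(x)=Q(D)x^d$, then the \emph{symmetric additive convolution} of $p$ and $q$ is
\begin{equation}\label{eq:conv}
(p\boxplus_d q)(x)=Q(D)p(x)=\frac1{d!}\sum_{j=0}^d p^{(j)}(x)\,q^{(d-j)}(0).
\end{equation}
It is real-rooted if $p$ and $q$ are, see~\cite{MSS}. Denote by $\mu[p]$ the empirical root distribution of $p$, and by $G_\mu(z)=\int(z-a)^{-1}\mu(da)$ the Cauchy transform of a probability measure $\mu$ on $\R$.

We call $E\in\R$ a \emph{bulk point} of the free convolution $\mu\boxplus\nu$ if $G_{\mu\boxplus\nu}(E+iy)$ has a finite limit $g$ as $y\downarrow0$, and $\varrho:=-\Im g/\pi>0$. Almost every point for the absolutely continuous part of $\mu\boxplus\nu$ is a bulk point, and $\varrho$ is the density there.

\begin{namedtheorem}[Main Result~I]\emph{(Proved in Sec.~\ref{sec:conv}.)}
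Let $\mu,\nu$ be probability measures on $\R$ such that neither is a point mass and one has at least three points in its support. Let $p_d,q_d$ be monic real-rooted polynomials of degree $d$ with $\mu[p_d]\to\mu$ and $\mu[q_d]\to\nu$ weakly. Let $E$ be a bulk point of $\mu\boxplus\nu$, and let $x_d\to E$ be real. Then there are $A_d\in\C\setminus\{0\}$ such that
\[
(p_d\boxplus_d q_d)\Big(x_d+\frac sd\Big)=A_d\,e^{gs}+\overline{A_d}\,e^{\bar gs}+o(|A_d|),
\]
locally uniformly in $s\in\C$. In particular, the roots within distance $O(1/d)$ of $x_d$ are eventually simple, and consecutive ones differ by $(1+o(1))/(d\varrho)$.
\end{namedtheorem}

No rate of convergence, boundedness or separation is required of the roots of $p_d,q_d$. This is the finite free counterpart of bulk universality for sums of random matrices~\cite{CL}. For related lattice limits, see~\cite{GK,KT}. The three-point assumption cannot be dropped, as Example~\ref{ex:legendre} shows.

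\subsection{Special setting: Repeated differentiation}

Let $f$ be a real entire function, say with $f(0)=1$. The number $f^{(n)}(0)$ is the value at the origin of the polynomial $f(D)x^n$, whose finite free cumulants are the first $n$ Taylor coefficients of $-(f'/f)(ng)$, as a function of $g$. A law with all these coefficients as its \emph{free} cumulants has inverse Cauchy transform $1/g-(f'/f)(ng)$. So the analogue of a bulk point is a nonreal solution $w=ng$ of
\begin{equation}\label{eq:saddle}
w\,\frac{f'(w)}{f(w)}=n.
\end{equation}
In Thm.~\ref{thm:uniform}, we show that any such solution yields a cosine approximation of $f^{(n)}$. The error is governed by a single parameter, and the constants do not depend on $f$ or $n$.

We say that $f$ \emph{satisfies cosine universality} if there are real numbers $A_n,B_n,C_n,D_n$, with $C_n>0$ and $|D_n|\le C_n$, such that
\begin{equation}\label{eq:cosine}
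A_ne^{B_nz}f^{(n)}(C_nz+D_n)\longrightarrow\cos\pi z,\quad\text{locally uniformly in }z\in\C.
\end{equation}
A shift of the order of one spacing is unavoidable, because the odd derivatives of an even function vanish at the origin. Let $M(r)=\max_{|z|=r}|f(z)|$, and let $n_+(r)$ and $n_-(r)$ count the zeros in $(0,r]$ and $[-r,0)$.

\begin{namedtheorem}[Main Result~II]\emph{(Proved in Sec.~\ref{sec:cos}.)}
Let $f$ be a real entire function of order less than two with infinitely many zeros $a_j$, all of them real.

(a) Suppose that, for all large $r$, each of the two intervals $[\pm r-h(r),\pm r+h(r)]$ contains at least $Z(r)$ zeros, where $0<h(r)\le r/2$ and
\begin{equation}\label{eq:density}
Z(r)\to\infty,\qquad Z(r)\ge 9\,\frac{h(r)^2}{r^2}\,\log M(er).
\end{equation}
Then $f$ satisfies cosine universality.

(b) The hypothesis of (a) holds in each of the following cases, where $c_\pm>0$.
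\begin{itemize}
\item $n_\pm(r)\sim c_\pm r^\rho L(r)$, with $\rho\in(0,2)$ and $L$ slowly varying, and $\log M(r)=O(r^\rho L(r))$. The last condition is automatic if $f$ has order $\rho\ne1$.
\item $f$ has order one and $n_\pm(r)=c_\pm r(\log r)^{b_\pm}+O(r^{1-\eps})$, for some $b_\pm\in\R$ and $\eps>0$.
\end{itemize}

(c) If $f$ is even, then it satisfies cosine universality if and only if
\begin{equation}\label{eq:even}
\sum_j\frac{a_j^2r^2}{(a_j^2+r^2)^2}\longrightarrow\infty,\quad\text{as }r\to\infty.
\end{equation}
\end{namedtheorem}

The conjecture in~\cite{FR} leaves the required regularity unspecified. Parts (a) and (b) establish it with an explicit hypothesis, for every order in $(0,2)$. Part (c) determines the exact hypothesis in the setting of~\cite{COR}; for instance, $n_+(2r)-n_+(r)\to\infty$ is enough. We do not claim that~\eqref{eq:density} is necessary. A version that also covers functions with zeros on a half-line is Thm.~\ref{thm:criterion}.

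\subsection{Application to the Riemann xi-function}

Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$ and $\Xi(t)=\xi(\frac12+it)$. Ki's theorem describes $\Xi^{(n)}$ near the origin. A different question is to describe, for fixed $n$, its zeros up to a large height. Conrey~\cite{Co} proved that a proportion $1-O(n^{-2})$ of them are real and simple. Rezvyakova~\cite{R} obtained explicit bounds of the same order, and we know of no faster unconditional rate. The zeros are also expected to approach equal spacing as $n$ grows~\cite{FR,FGL}.

For $\eta>0$, call a zero $\gamma>1$ of $\Xi^{(n)}$ \emph{$\eta$-regular} if it is simple and the next real zero $\gamma^+$ satisfies $\big|(\gamma^+-\gamma)\frac{\log\gamma}{2\pi}-1\big|\le\eta$.

\begin{namedtheorem}[Main Result~III]\emph{(Proved in Sec.~\ref{sec:xi}.)}
For every $\eta>0$ there are $c>0$ and $n_0$ such that, for all $n\ge n_0$,
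\[
\liminf_{T\to\infty}\ \frac{\#\{\eta\text{-regular real zeros of }\Xi^{(n)}\text{ in }(1,T]\}}{\#\{\text{complex zeros of }\Xi^{(n)}\text{ with real part in }(0,T]\}}\ \ge\ 1-e^{-cn}.
\]
\end{namedtheorem}

The Riemann hypothesis is not assumed.

\subsection{Organization of the paper}

Sec.~\ref{sec:prelims} collects the tools. Main Results~I, II and III are proved in Secs.~\ref{sec:conv}, \ref{sec:cos} and~\ref{sec:xi}, which can be read independently of one another.

\subsection*{A remark on the notation}

Zeros are counted with multiplicity, $\C^+$ is the open upper half-plane, and square roots are principal. The notations $X\ll Y$ and $X=O(Y)$ have the same meaning.

\section{Preliminaries}\label{sec:prelims}

\subsection{The symmetric additive convolution as an integral}

For $t>0$ and $z\ne0$, let $z^*=t/\bar z$. Let $\sigma_t$ be the probability measure on $\C$ with density $t/(\pi(t+|z|^2)^2)$.

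\begin{lemma}\label{lem:integral}
For monic $p,q$ of degree $d$, any $x\in\C$ and any $t>0$,
\[
(p\boxplus_dq)(x)=(d+1)\int_\C\frac{p(x+z)\,q(z^*)}{(z+z^*)^d}\,\sigma_t(dz).
\]
\end{lemma}
\begin{proof}
For $0\le j,k\le d$, the function $z^j(z^*)^k/(z+z^*)^d$ is bounded. Since $z$ and $z^*$ have the same argument, its integral vanishes unless $j+k=d$. In that case the function equals $\theta^j(1-\theta)^k$, where $\theta=|z|^2/(t+|z|^2)$ is uniformly distributed on $[0,1]$ under $\sigma_t$. The integral is then $j!\,k!/(d+1)!$. Now expand $p(x+z)$ and $q(z^*)$ and compare with~\eqref{eq:conv}.
\end{proof}

\subsection{Subordination}

Put $h_\mu(z)=1/G_\mu(z)-z$. If $\mu$ is not a point mass, then $h_\mu$ maps $\C^+$ to $\C^+$. The subordination theorem, see~\cite{BB}, states that there are holomorphic maps $\omega_1,\omega_2\colon\C^+\to\C^+$ with
\begin{equation}\label{eq:subord}
G_{\mu\boxplus\nu}(z)=G_\mu(\omega_1(z))=G_\nu(\omega_2(z))=\frac1{\omega_1(z)+\omega_2(z)-z}.
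\end{equation}
We need the following qualitative form of the stability of this system, which is studied in~\cite{BES}.

\begin{lemma}\label{lem:subord}
In the setting of Main Result~I, write $\mu_d=\mu[p_d]$ and $\nu_d=\mu[q_d]$. For large $d$, there are points $\omega_{1,d},\omega_{2,d}$, converging to limits in $\C^+$, such that
\[
G_{\mu_d}(\omega_{1,d})=G_{\nu_d}(\omega_{2,d})=\frac1{\omega_{1,d}+\omega_{2,d}-x_d}\longrightarrow g.
\]
\end{lemma}
\begin{proof}
Let $z=E+iy$ with $y\downarrow0$ in~\eqref{eq:subord}. Since $\Im(1/g)>0$, along a subsequence one of the two imaginary parts, say $\Im\omega_1(z)$, stays away from zero. Then $\omega_1(z)$ stays bounded, for otherwise $G_\mu(\omega_1(z))$ would have $0$ as a limit point. Let $\omega_1\in\C^+$ be a limit point. Along the corresponding subsequence, $\omega_2(z)=z+h_\mu(\omega_1(z))$ tends to $\omega_2=E+h_\mu(\omega_1)\in\C^+$. Also $\omega_1=E+h_\nu(\omega_2)$ and $G_\mu(\omega_1)=g$.

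The Schwarz--Pick lemma gives $|h_\mu'(\omega_1)|\le\Im\omega_2/\Im\omega_1$ and $|h_\nu'(\omega_2)|\le\Im\omega_1/\Im\omega_2$. Equality in the first bound would make $h_\mu$ a M\"obius map, so that $\mu$ would be supported on two points, and likewise for the second. Hence $|h_\mu'(\omega_1)h_\nu'(\omega_2)|<1$, and $\omega_1$ is a simple zero of $\omega-E-h_\nu(E+h_\mu(\omega))$. By Hurwitz's theorem, $\omega-x_d-h_{\nu_d}(x_d+h_{\mu_d}(\omega))$ has a zero $\omega_{1,d}\to\omega_1$. Take $\omega_{2,d}=x_d+h_{\mu_d}(\omega_{1,d})$.
\end{proof}

\subsection{The Laguerre--P\'olya class}

This class consists of the functions
\begin{equation}\label{eq:LP}
f(z)=Cz^me^{\beta z-\alpha z^2/2}\prod_j\Big(1-\frac z{a_j}\Big)e^{z/a_j},
\end{equation}
where $C,a_j\in\R\setminus\{0\}$, $m\in\Z_{\ge0}$, $\beta\in\R$, $\alpha\ge0$ and $\sum a_j^{-2}<\infty$. By Hadamard's theorem, it contains all real entire functions of order less than two with only real zeros.

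\begin{lemma}\label{lem:concave}
For each $r>0$, $\log|f(re^{i\psi})|$ is a concave function of $\cos\psi$. It is strictly concave if the product in~\eqref{eq:LP} is not empty, and its derivative at $\cos\psi=0$ is $r\Re(f'/f)(ir)$.
\end{lemma}
\begin{proof}
With $c=\cos\psi$, the function equals, up to a constant,
\[
\beta rc-\alpha r^2c^2+\sum_j\Big(\frac12\log\Big(1-\frac{2rc}{a_j}+\frac{r^2}{a_j^2}\Big)+\frac{rc}{a_j}\Big).
\]
Each term is concave, and the logarithms are strictly so. The last claim is the chain rule.
\end{proof}

For a solution $w$ of~\eqref{eq:saddle}, define
\begin{equation}\label{eq:v}
v=\Big(z\frac d{dz}\Big)^2\log f(z)\Big|_{z=w}=n-m-\alpha w^2-\sum_j\frac{w^2}{(w-a_j)^2}.
\end{equation}

\begin{lemma}\label{lem:pick}
Let $w\in\C^+$ solve~\eqref{eq:saddle}. Then
\begin{equation}\label{eq:mass}
m+\alpha|w|^2+\sum_j\frac{|w|^2}{|w-a_j|^2}=n,\qquad\text{and consequently}\quad|v|\le2n.
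\end{equation}
Moreover,
\begin{equation}\label{eq:factor}
z\frac{f'(z)}{f(z)}-n=-\frac{(z-w)(z-\bar w)}{z}\,\Pi(z),\qquad
\Pi(z):=\alpha z+\sum_j\frac1{|w-a_j|^2}\cdot\frac{a_jz}{a_j-z},
\end{equation}
and $\Pi$ either vanishes identically or maps $\C^+$ to $\C^+$. Finally, $v=-2i(\Im w)\Pi(w)$, so that
\begin{equation}\label{eq:Rev}
\Re v=2(\Im w)^2\Big(\alpha+\sum_j\frac{a_j^2}{|w-a_j|^4}\Big).
\end{equation}
\end{lemma}
\begin{proof}
The identity in~\eqref{eq:mass} is the imaginary part of $f'(w)/f(w)=n/w$. Next,
\[
z\frac{f'(z)}{f(z)}-n=m-n+\beta z-\alpha z^2+\sum_j\Big(1+\frac z{a_j}+\frac{a_j}{z-a_j}\Big)
\]
vanishes at $w$ and $\bar w$. It therefore equals $(z-w)(z-\bar w)$ times its second divided difference at $z,w,\bar w$, which is $-\Pi(z)/z$. The remaining claims follow from $\frac{az}{a-z}=-a+\frac{a^2}{a-z}$ and from differentiating~\eqref{eq:factor} at $w$.
\end{proof}

\subsection{Laplace's method}

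\begin{lemma}\label{lem:laplace}
Let $\Phi,\chi\colon[-1,1]\to\C$ be smooth. Assume that $\Phi(0)=\Phi'(0)=0$, $\Phi''(0)=-\lambda\neq0$, $\Re\lambda\ge|\lambda|/2$, $|\Phi'''|\le|\lambda|/2$ and $|\chi|,|\chi'|\le B$. Then $\Re\Phi(\tau)\le-|\lambda|\tau^2/6$, and
\[
\int_{-1}^1e^{\Phi(\tau)}\chi(\tau)\,d\tau=\sqrt{2\pi/\lambda}\,\Big(\chi(0)+O\big(B|\lambda|^{-1/2}\big)\Big),
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
Taylor's formula gives $|\Phi(\tau)+\lambda\tau^2/2|\le|\lambda||\tau|^3/12$, and hence the first claim. It follows that
\[
\big|e^{\Phi(\tau)}\chi(\tau)-e^{-\lambda\tau^2/2}\chi(0)\big|\le B\big(|\lambda||\tau|^3+|\tau|\big)e^{-|\lambda|\tau^2/6}.
\]
The integral of this bound is $O(B/|\lambda|)$, and so is that of $e^{-\lambda\tau^2/2}\chi(0)$ over $|\tau|>1$.
\end{proof}

\section{Crystallization of the symmetric additive convolution}\label{sec:conv}

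\begin{proof}[\textbf{Proof of Main Result~I}]
We may assume that $\mu$ has at least three points in its support. The variable $s$ ranges over a fixed compact set, and constants do not depend on $d$ or $s$.

\smallskip
\textbf{Step 1 (Choice of the contour).}
Take the points from Lem.~\ref{lem:subord} and drop the index $d$ from them. Put
\[
F=\omega_1+\omega_2-x_d,\qquad\theta_k=\Im\omega_k/\Im F,\qquad\text{so that}\quad\theta_1+\theta_2=1.
\]
The numbers $\omega_1-\theta_1F$ and $\omega_2-\theta_2F$ are real, they converge, and their sum is $x_d$. Subtracting them from the roots of $p_d$ and $q_d$, respectively, we reduce to the case
\[
x_d=0,\qquad\omega_1=\theta_1F,\qquad\omega_2=\theta_2F.
\]
We apply Lem.~\ref{lem:integral} with $t=\theta_1\theta_2|F|^2$, for which $\omega_1^*=\omega_2$. Write the integrand, at $x=s/d$, as $W_d\,I_d(z,s)$, where
\[
W_d=\frac{p_d(\omega_1)q_d(\omega_2)}{F^d},\qquad
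I_d(z,s)=\frac{p_d(z+s/d)}{p_d(\omega_1)}\cdot\frac{q_d(z^*)}{q_d(\omega_2)}\cdot\frac{F^d}{(z+z^*)^d}.
\]

\textbf{Step 2 (A bound on the whole contour).}
The imaginary and real parts of $G_{\mu_d}(\omega_1)=1/F$, together with $\mu_d(\R)=1$, give in turn
\[
\int\frac{\mu_d(da)}{|\omega_1-a|^2}=\frac1{\theta_1|F|^2},\qquad
\int\frac{a\,\mu_d(da)}{|\omega_1-a|^2}=0,\qquad
\int\frac{a^2\,\mu_d(da)}{|\omega_1-a|^2}=\theta_2.
\]
The same holds for $\nu_d$ with the indices exchanged. Consequently,
\begin{equation}\label{eq:means}
\int\Big|\frac{z-a}{\omega_1-a}\Big|^2\mu_d(da)=\frac{|z|^2+t}{\theta_1|F|^2},\qquad
\int\Big|\frac{z^*-b}{\omega_2-b}\Big|^2\nu_d(db)=\theta_1\frac{|z|^2+t}{|z|^2}.
\end{equation}
By the inequality of arithmetic and geometric means, $|q_d(z^*)/q_d(\omega_2)|^{2/d}$ is at most the second quantity. Since $|z+z^*|=(|z|^2+t)/|z|$, we obtain
\[
\log|I_d(z,s)|^2\le d\int\log X_s(a)\,\mu_d(da),\qquad
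X_s(a):=\frac{\theta_1|F|^2}{|z|^2+t}\,\Big|\frac{z+s/d-a}{\omega_1-a}\Big|^2.
\]
Uniformly in $z$ and $a$, the function $X_s$ is bounded and $X_s=X_0+O(1/d)$. Also $\int X_0\,d\mu_d=1$, by~\eqref{eq:means}. On a bounded range, $\log X\le X-1-c(X-1)^2$ for some $c>0$. Hence
\begin{equation}\label{eq:defect}
\log|I_d(z,s)|^2\le O(1)-cd\int(X_0-1)^2\,d\mu_d.
\end{equation}

Write $X_0(a)-1=Y(a)/|\omega_1-a|^2$, where $Y$ is a real polynomial of degree at most two, and let $\|Y\|$ be the norm of its coefficient vector. The integral in~\eqref{eq:defect} is a quadratic form in $Y$. Its coefficients are integrals of bounded continuous functions, so they converge. The limiting form is positive definite, because $\mu$ has three points in its support. Thus the integral is $\gg\|Y\|^2$ for large $d$.

If $\Im z\ge0$, then $z$ is the root in the closed upper half-plane of $Y(a)+(a-\omega_1)(a-\bar\omega_1)$. A simple root is a locally Lipschitz function of the coefficients, so $\|Y\|\gg\min(1,|z-\omega_1|)$. We conclude that, with a new $c>0$,
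\begin{equation}\label{eq:domination}
|I_d(z,s)|\ll\exp\big(-cd\min(1,|z-\omega_1|^2)\big),\quad\text{for }\Im z\ge0.
\end{equation}

\textbf{Step 3 (Conclusion of the argument).}
The function
\[
\Psi_d(z_1,z_2)=\frac1d\log\frac{p_d(z_1)}{p_d(\omega_1)}+\frac1d\log\frac{q_d(z_2)}{q_d(\omega_2)}-\log\frac{z_1+z_2}F
\]
is holomorphic on $\C^+\times\C^+$ and converges locally uniformly, since its gradient does. By Lem.~\ref{lem:subord}, it vanishes together with its gradient at $(\omega_1,\omega_2)$. For $z=\omega_1+u/\sqrt d$ with $u$ fixed, it follows that
\[
\log I_d(z,s)=d\,\Psi_d(z,z^*)+sG_{\mu_d}(z)+o(1)\longrightarrow gs-\mathcal Q(u),
\]
where $\mathcal Q$ is a complex-valued quadratic form in $(\Re u,\Im u)$. By~\eqref{eq:domination}, $\Re\mathcal Q$ is positive definite, so the Gaussian integral of $e^{-\mathcal Q}$ is not zero. Dominated convergence gives
\[
(d+1)\int_{\C^+}I_d(z,s)\,\sigma_t(dz)\longrightarrow\kappa\,e^{gs},\qquad\kappa\ne0.
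\]
The left side is entire in $s$ and locally bounded, so the convergence is locally uniform. The contribution of the lower half-plane to the integral in Lem.~\ref{lem:integral} is the complex conjugate of the contribution of $\C^+$ at $\bar s$. This proves the formula with $A_d=\kappa W_d$. The statement on the roots follows from Hurwitz's theorem, applied along subsequences where $A_d/|A_d|$ converges.
\end{proof}

\begin{example}\label{ex:legendre}
Let $d=2k$ and $p_d=q_d=(x^2-1)^k$. Then $\mu\boxplus\nu$ is the arcsine law on $[-2,2]$, and $0$ is a bulk point. By~\cite{MSS}, $p_d\boxplus_dq_d$ is the expected characteristic polynomial of the sum of two independent, unitarily invariant, traceless reflections. The eigenvalues of this sum are $\pm2\sqrt{y_i}$, where $y_1,\dots,y_k$ form the Jacobi unitary ensemble with constant weight on $[0,1]$. By Heine's formula, $p_d\boxplus_dq_d$ is a multiple of the Legendre polynomial $P_k(1-x^2/2)$. At $x=s/d$, this tends to the Bessel function $J_0(s/2)$, whose zeros are not equally spaced.
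\end{example}

\section{Cosine universality}\label{sec:cos}

\subsection{A uniform estimate}

For derivatives, the integral of Lem.~\ref{lem:integral} is replaced by Cauchy's integral. The role of the arithmetic and geometric means is played by Lem.~\ref{lem:concave}.

\begin{theorem}\label{thm:uniform}
Let $f$ be of the form~\eqref{eq:LP}, let $n\ge1$, and let $w=re^{i\theta}$, $0<\theta<\pi$, solve~\eqref{eq:saddle}. With $v$ as in~\eqref{eq:v}, put
\[
V=|v|\sin^2\theta,\qquad\ell=\frac{\pi r}{n\sin\theta}.
\]
For every $R>0$ there are constants $V_0,C_0>0$, depending only on $R$, such that if $V\ge V_0$, then
\[
\left|\frac{f^{(n)}(\ell s)}{A\,e^{\pi s\cot\theta}}-\cos(\pi s-\varphi)\right|\le\frac{C_0}{\sqrt V},\quad\text{for all complex }|s|\le R.
\]
Here $A>0$ and $\varphi\in(-\pi,\pi]$ are defined by $Ae^{i\varphi}=2\,n!\,f(w)\,w^{-n}(2\pi v)^{-1/2}$.
\end{theorem}

\begin{proof}
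Implied constants depend only on $R$. We use the coordinate $z=we^{iu}$, in which $\C^+$ is the strip $-\theta<\Re u<\pi-\theta$, and we set
\[
\Phi(u)=\log\frac{f(we^{iu})}{f(w)}-inu.
\]

\textbf{Step 1 (The phase near the saddle point).}
By~\eqref{eq:factor},
\[
\Phi'(u)=2ir\big(\cos\theta-\cos(\theta+u)\big)\,\Pi(we^{iu}),\qquad\Phi''(0)=-v.
\]
The map $u\mapsto\Pi(we^{iu})$ sends the disc $|u|<\sin\theta$ into $\C^+$. On the disc $|u|\le\frac12\sin\theta$, the Schwarz lemma gives $|\Pi(we^{iu})|\le3|\Pi(w)|$, and also $|\cos\theta-\cos(\theta+u)|\le\sin^2\theta$. So $|\Phi'|\le3|v|\sin\theta$ there, and Cauchy's estimate gives
\[
|\Phi'''(u)|\le96\,|v|/\sin\theta,\quad\text{for }|u|\le\tfrac14\sin\theta.
\]
By~\eqref{eq:Rev}, $|\arg v|\le\pi/2$. Put
\[
\delta=\frac1{200},\qquad u_0=\delta\sin\theta\;e^{-\frac i2\arg v},\qquad\lambda=vu_0^2=\delta^2V.
\]
Then $\tau\mapsto\Phi(\tau u_0)$ satisfies the hypotheses of Lem.~\ref{lem:laplace}. In particular, $|u_0\Phi'(\pm u_0)\pm\lambda|\le\lambda/4$. Since $|\arg u_0|\le\pi/4$ and $\frac1{\sqrt2}-\frac14>\frac13$, we get
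\begin{equation}\label{eq:endpoints}
\Re\Phi(\pm u_0)\le-\frac\lambda6,\qquad\pm\Re\Phi'(\pm u_0)\le-\frac{\delta V}{3\sin\theta}.
\end{equation}

\textbf{Step 2 (The rest of the contour).}
Let $\Gamma$ be the path that crosses the strip from left to right, horizontally up to $-u_0$, then along $[-u_0,u_0]$, and then horizontally again. In the $z$-plane, the horizontal pieces are arcs of circles centered at the origin.

On the right piece, write $u=u_0+y$ with $y\ge0$, so that $\arg z=\psi_0+y\le\pi$, where $\psi_0=\theta+\Re u_0$. By Lem.~\ref{lem:concave}, $\Re\Phi$ lies below its tangent line as a function of $\cos(\psi_0+y)$. That is,
\[
\Re\Phi(u_0+y)\le\Re\Phi(u_0)+\Re\Phi'(u_0)\,\frac{\cos\psi_0-\cos(\psi_0+y)}{\sin\psi_0}.
\]
The last fraction is at least $y/2$, because the sine is concave and nonnegative on $[0,\pi]$. The left piece is treated in the same way. By~\eqref{eq:endpoints},
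\begin{equation}\label{eq:arcs}
\Re\Phi\big(\pm(u_0+y)\big)\le-\frac\lambda6-\frac{\delta Vy}{6\sin\theta}.
\end{equation}

\textbf{Step 3 (Conclusion of the argument).}
By~\eqref{eq:mass}, $V\le2n\sin^2\theta$. On $\Gamma$ we have $|z|\ge r/2$, so $|\ell s/z|\ll1/V$ and $n|\ell s/z|^2\ll1/V$. For $V_0$ large, the image of $\Gamma$ and its mirror image therefore form a contour that winds once around $\ell s$. The contribution of $\Gamma$ to Cauchy's formula for $f^{(n)}(\ell s)$ is
\[
\frac{n!\,f(w)}{2\pi w^n}\int_\Gamma e^{\Phi(u)}\Big(1-\frac{\ell s}z\Big)^{-n-1}du
=\frac{n!\,f(w)}{2\pi w^n}\,e^{n\ell s/w}\int_\Gamma e^{\Phi(u)}\chi(u)\big(1+O(V^{-1})\big)\,du,
\]
where
\[
\chi(u)=\exp\Big(\frac{\pi se^{-i\theta}(e^{-iu}-1)}{\sin\theta}\Big),\qquad\frac{n\ell s}w=\pi s\cot\theta-i\pi s.
\]
The function $\tau\mapsto\chi(\tau u_0)$ and its derivative are $O(1)$ on $[-1,1]$. By Lem.~\ref{lem:laplace}, the integral over $[-u_0,u_0]$ is $\sqrt{2\pi/v}\,(1+O(V^{-1/2}))$. On the horizontal pieces, $\log|\chi|\ll1+y/\sin\theta$. By~\eqref{eq:arcs}, they contribute $O(e^{-\lambda/6}\sin\theta)$ once $V_0$ is large, and this is $O(|v|^{-1/2}V^{-1/2})$.

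So $\Gamma$ contributes $\frac12Ae^{\pi s\cot\theta}\big(e^{i(\varphi-\pi s)}+O(V^{-1/2})\big)$. Its mirror image contributes the complex conjugate of this quantity at $\bar s$. Adding the two finishes the proof.
\end{proof}

\subsection{Proof of Main Result~II}

It remains to find a nonreal solution of~\eqref{eq:saddle} with large $V$.

\begin{lemma}\label{lem:max}
Let $f$ be of the form~\eqref{eq:LP}, with infinitely many zeros. For large $n$, Eqn.~\eqref{eq:saddle} has a solution $w$ with $\Im w\ge0$ such that $r=|w|$ satisfies $|f(w)|=M(r)$ and
\begin{equation}\label{eq:maxbound}
\sum_j\frac{r^2}{|w-a_j|^2}\le n\le\log M(er).
\end{equation}
Moreover, $r\to\infty$ as $n\to\infty$.
\end{lemma}
\begin{proof}
By Lem.~\ref{lem:concave}, the maximum of $|f|$ on $|z|=r$ is attained at exactly one point $w$ with $\Im w\ge0$. The angular derivative of $\log|f|$ vanishes there, so $wf'(w)/f(w)$ is real. Since the maximizer is unique up to conjugation, the convex function $\log r\mapsto\log M(r)$ is differentiable, with derivative $wf'(w)/f(w)$. This derivative is continuous, and it increases from $m$ to $\infty$, because $f$ is not a polynomial. It therefore equals $n$ at some radius $r$, and $r\to\infty$. By convexity, $n\le\log M(er)-\log M(r)\le\log M(er)$ for large $n$.

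If $\Im w>0$, the first inequality in~\eqref{eq:maxbound} follows from~\eqref{eq:mass}. If $w$ is real, then $-v$ is the second angular derivative of $\log|f|$ at a maximum. So $v\ge0$, and the inequality follows from~\eqref{eq:v}.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $f$ be of the form~\eqref{eq:LP}. Put $\varsigma(r)=1$ if $\Re(f'/f)(ir)\ge0$, and $\varsigma(r)=-1$ otherwise. Suppose that, for all large $r$, at least $Z(r)$ zeros satisfy $|a_j-\varsigma(r)r|\le h(r)$, where $0<h(r)\le r/2$ and~\eqref{eq:density} holds. Then $f$ satisfies cosine universality.
\end{theorem}
\begin{proof}
Take $w,r$ from Lem.~\ref{lem:max} and put $y=\Im w$. By Lem.~\ref{lem:concave}, $\varsigma(r)\Re w\ge0$, and hence $|w-\varsigma(r)r|\le\sqrt2\,y$. Each of the zeros in the hypothesis thus satisfies $|w-a_j|\le\sqrt2\,y+h$. By~\eqref{eq:density} and~\eqref{eq:maxbound},
\[
9nh^2\le Z(r)\,r^2\le n(\sqrt2\,y+h)^2.
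\]
It follows that $y\ge\sqrt2\,h>0$. The same zeros then satisfy $|w-a_j|\le3y$ and $|a_j|\ge r/2$, so~\eqref{eq:Rev} gives
\[
V\ge\frac{y^2}{r^2}\Re v\ge2\sum_j\frac{a_j^2y^4}{r^2|w-a_j|^4}\ge\frac{Z(r)}{162}\longrightarrow\infty.
\]
Thm.~\ref{thm:uniform}, with $s=z+\varphi/\pi$, now gives~\eqref{eq:cosine} with $B_n=-\pi\cot\theta$, $C_n=\ell$ and $D_n=\ell\varphi/\pi$.
\end{proof}

\begin{proof}[\textbf{Proof of Main Result~II}]
Part (a) is contained in Thm.~\ref{thm:criterion}.

\smallskip
\textbf{Part (b).}
In the first case, take $h(r)=\delta r$. The two intervals contain
\[
(c_\pm+o(1))\big((1+\delta)^\rho-(1-\delta)^\rho\big)r^\rho L(r)
\]
zeros, while $9\delta^2\log M(er)=O(\delta^2r^\rho L(r))$. So~\eqref{eq:density} holds for a small fixed $\delta$. If $f$ has order $\rho\ne1$, let $k=\lfloor\rho\rfloor$. Hadamard's theorem and Borel's estimate for canonical products, see~\cite[Lecture~4]{L}, give
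\[
\log M(r)\ll\log r+r^k+r^k\int_0^r\frac{n_+(x)+n_-(x)}{x^{k+1}}\,dx+r^{k+1}\int_r^\infty\frac{n_+(x)+n_-(x)}{x^{k+2}}\,dx.
\]
By Karamata's theorem, this is $O(r^\rho L(r))$.

In the second case, assume $\eps<1$ and take $h(r)=r^{1-\eps/2}$. Each interval contains $r^{1-\eps/2+o(1)}$ zeros, while $h(r)^2r^{-2}\log M(er)\le r^{1-\eps+o(1)}$.

\smallskip
\textbf{Part (c).}
For even $f$, Lem.~\ref{lem:concave} shows that $M(r)=|f(ir)|$. At $w=ir$, the quantity $v(r)=(r\frac d{dr})^2\log M(r)$ is twice the sum in~\eqref{eq:even}, and $V=v(r)$. So~\eqref{eq:even} is sufficient, by Lem.~\ref{lem:max} and Thm.~\ref{thm:uniform}.

Conversely, assume~\eqref{eq:cosine}. Take any sequence of even $n$ along which $D_n/C_n$ has a limit $\delta$. For suitable constants $A_n'$,
\[
g_n(z):=A_n'e^{B_nz}f^{(n)}(C_nz)\longrightarrow\cos\pi(z-\delta).
\]
Since $g_n(z)=e^{2B_nz}g_n(-z)$, the numbers $B_n$ converge to some $B$, and $\cos\pi(z-\delta)=e^{2Bz}\cos\pi(z+\delta)$. This forces $B=0$ and $\delta\in\Z$. Hence $A_n'f^{(n)}(C_nz)\to\pm\cos\pi z$, and therefore
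\[
f^{(n)}(0)\,f^{(n+4)}(0)\big/f^{(n+2)}(0)^2\longrightarrow1.
\]
As the subsequence was arbitrary, this holds along all even $n$.

Now $M(r)=\sum_kc_kr^{2k}$, where $c_k=|f^{(2k)}(0)|/(2k)!$, and we have shown that $c_kc_{k+2}/c_{k+1}^2\to1$. The probability weights $\pi_k=c_kr^{2k}/M(r)$ have variance $v(r)/4$, and their mode $k_0$ tends to infinity with $r$. We have $\pi_{k_0}/\pi_{k_0-1}\ge1\ge\pi_{k_0+1}/\pi_{k_0}$, and quotients of consecutive ratios of this kind tend to one. So $\pi_{k_0+j}/\pi_{k_0}\to1$ for every fixed $j$. Then the largest weight tends to zero, and the variance tends to infinity. This is~\eqref{eq:even}.
\end{proof}

\begin{example}
One has $\Re(f'/f)(ir)=\beta+\sum_j\frac{r^2}{a_j(a_j^2+r^2)}$. If all $a_j$ have the same sign and $\sum|a_j|^{-1}=\infty$, then $\varsigma(r)$ is eventually that sign. Thus Thm.~\ref{thm:criterion} applies to $1/\Gamma(z)$, with $h=\sqrt r$, and to the Airy function, with $h=\delta r$ and $\delta$ small. On the other hand, $\cos\sqrt z$ does not satisfy cosine universality, because all its derivatives have only positive zeros.
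\end{example}

\section{Zeros of the derivatives of the Riemann xi-function}\label{sec:xi}

Without the Riemann hypothesis, Lem.~\ref{lem:concave} is not available for $\Xi$. However, the saddle point lies at a distance of order $n$ mean spacings from the real axis. Outside an exponentially small set of heights, the zeros are real and uniformly distributed up to errors that are small on this scale, and this will be enough.

Let $N(T)=\frac T{2\pi}\log\frac T{2\pi e}+\frac78+S(T)+O(1/T)$ count the zeros $\beta+i\gamma$ of $\xi$ with $0<\gamma\le T$. We use the following unconditional results, valid for large $T$ and $t$.

\begin{itemize}
\item[(Z1)] (Selberg; see~\cite[Thm.~9.19(C)]{T}.) Uniformly for $\frac12\le\sigma\le1$, the number of zeros with $\beta>\sigma$ and $0<\gamma\le T$ is $O(T^{1-(\sigma-1/2)/4}\log T)$.
\item[(Z2)] (Tsang~\cite[Thm.~4]{Ts}.) There is an absolute constant $C$ such that, for $0<h<1$ and $k\in\Z_{\ge1}$,
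\[
\int_T^{2T}|S(t+h)-S(t)|^{2k}\,dt\le T\,(Ck)^k\big(k+\log(2+h\log T)\big)^k.
\]
\item[(Z3)] (See~\cite[Thms.~9.2 and~9.6(A)]{T}.) One has $N(t+1)-N(t)=O(\log t)$, and for $s=\sigma+it$ with $-1\le\sigma\le2$,
\[
\frac{\xi'}{\xi}(s)=\sum_{|\gamma-t|\le1}\frac1{s-\beta-i\gamma}+O(\log t).
\]
\item[(Z4)] (Conrey~\cite{Co}.) The function $\Xi^{(n)}$ has $N(T)+O_n(\log T)$ zeros with real part in $(0,T]$.
\end{itemize}

In this section, $\eps>0$ is small, $n$ is large in terms of $\eps$, and $T$ is large in terms of $\eps$ and $n$. Implied constants are absolute. We put
\[
m=\eps n,\qquad y_0=\sqrt\eps\,n,\qquad H=e^m,\qquad L=\log T,\qquad K=\lfloor L/4\pi\rfloor.
\]
For $t\in[T+1,2T-1]$, consider the real entire function $f(z)=\Xi(t+2\pi z/L)$.

\subsection{The logarithmic derivative at a typical height}

\begin{proposition}\label{prop:typical}
For all $t$ outside a set of measure $O(Te^{-m})$, there is $\kappa=O(1)$, with $\Im\kappa=-\pi$, such that for $|x|\le3H$,
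\begin{align}
(f'/f)(x+iy)&=\kappa+O(m/y),&&\text{if }y_0\le y\le H,\label{eq:logder}\\
|f(x+iy)|&\le e^{O(m)}\,|f(x+iy_0)|,&&\text{if }0\le y\le y_0.\label{eq:low}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1 (The exceptional set).}
Denote the zeros of $f$ by $a_j+ib_j$, and let $\mathcal N(x)=N(t+2\pi x/L)-N(t)$ be the counting function of their real parts. For $|x|\le K$,
\[
\mathcal N(x)-x=S(t+2\pi x/L)-S(t)+O(1).
\]
For each integer $|x|\le K$, let $k=\lceil m+2\log(2+|x|)\rceil$. Then $\log(2+2\pi|x|)\le2k$. By (Z2) and Markov's inequality, $|\mathcal N(x)-x|\ll k$ outside a set of $t$ of measure $Te^{-k}$.

By (Z1), the number of zeros with $|\beta-\frac12|>2\pi k/L$ and $0<\gamma\le3T$ is $O(TLe^{-k})$. Each of them gives a zero of $f$ with $|a_j-x|\le1$ only for a set of $t$ of measure $O(1/L)$. We sum both estimates over $x$ and use that $\mathcal N$ is monotone. Outside a set of measure $O(Te^{-m})$, we obtain
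\begin{equation}\label{eq:good}
|\mathcal N(a)-a|\ll\Delta(a),\qquad|b_j|\ll\Delta(a_j),\qquad\text{where }\Delta(a):=m+\log(2+|a|),
\end{equation}
for all real $|a|\le K$ and all zeros with $|a_j|\le K$. Fix such a $t$.

\smallskip
\textbf{Step 2 (Removal of the distant zeros).}
Let $P$ be the monic polynomial whose roots are the zeros of $f$ with $-K<a_j\le K$. It has real coefficients. The function $f'/f-P'/P$ is holomorphic on $|z|\le K/2$ and real on the real axis, and by (Z3) it is $O(1)$ there. Hence
\begin{equation}\label{eq:drift}
\frac{f'}f(z)-\frac{P'}P(z)=\kappa_0+O\Big(\frac{|z|}L\Big),\quad\text{for }|z|\le K/4,
\end{equation}
with $\kappa_0=O(1)$ real. We put $\kappa=\kappa_0-i\pi$.

\smallskip
\textbf{Step 3 (The nearby zeros).}
Let $z=x+iy$, with $|x|\le3H$ and $y_0\le y\le H$. For every real $a$, we have $\Delta(a)\ll m\log(2+|a-x|/y)$. In particular, $|b_j|\ll\sqrt\eps\,|z-a_j|$, so $|b_j|\le\frac12|z-a_j|$ for all roots of $P$. By~\eqref{eq:good}, an interval $x+y[l,l+1]$, $l\in\Z$, contains $O(y\log(2+|l|))$ of their real parts. Summing over the roots of $P$, we get
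\begin{equation}\label{eq:bsum}
\sum_j\frac{|b_j|}{|z-a_j|^2}\ll\sum_{l\in\Z}\frac{my\log^2(2+|l|)}{y^2(1+l^2)}\ll\frac my.
\end{equation}
By~\eqref{eq:bsum} and integration by parts,
\[
\frac{P'}P(z)=\int_{-K}^K\frac{d\mathcal N(a)}{z-a}+O\Big(\frac my\Big)
=\int_{-K}^K\frac{da}{z-a}+O\Big(\frac my+\frac{\Delta(K)}K+\int_\R\frac{\Delta(a)\,da}{|z-a|^2}\Big).
\]
For large $T$, this is $-i\pi+O(m/y)$. Together with~\eqref{eq:drift}, it proves~\eqref{eq:logder}.

Finally, let $z_0=x+iy_0$ and $0\le y\le y_0$. For each root of $P$,
\[
\frac{|x+iy-a_j-ib_j|^2}{|z_0-a_j-ib_j|^2}\le1+\frac{4y_0|b_j|}{|z_0-a_j-ib_j|^2}\le1+\frac{16\,y_0|b_j|}{|z_0-a_j|^2}.
\]
By~\eqref{eq:bsum}, the product of these ratios is at most $e^{O(m)}$. By~\eqref{eq:drift}, $\log|f/P|$ changes by $O(1)$ between $x+iy$ and $z_0$, since $\kappa_0$ is real. This proves~\eqref{eq:low}.
\end{proof}

\subsection{Proof of Main Result~III}

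\begin{proposition}\label{prop:count}
For $t$ as in Prop.~\ref{prop:typical}, the function $f^{(n)}$ has $H+O(n^2)$ zeros in the real interval $[0,H]$. They are simple, and consecutive ones differ by $1+O(\eps)$.
\end{proposition}

\begin{proof}
Let $w_0=n/\kappa$. Then $|w_0|\le n/\pi$ and $\Im w_0\gg n$. For $x\in[0,H]$, define
\[
A(x)=\frac{n!}{2\pi i}\int\frac{f(x+z)}{z^{n+1}}\,dz,
\]
where the integral is over the upper half of the circle $|z|=|w_0|$. By Cauchy's formula, $f^{(n)}(x)=2\Re A(x)$.

\smallskip
\textbf{Step 1 (The saddle point).}
On the disc $|z-w_0|\le\frac12\Im w_0$, Eqn.~\eqref{eq:logder} gives
\[
z\,(f'/f)(x+z)-n=\kappa z-n+O(m).
\]
By Rouch\'e's theorem, the left side has a unique zero $w$ in this disc. It depends continuously on $x$, and $w=w_0+O(m)$. Let $\Phi(u)=\log\big(f(x+we^{iu})/f(x+w)\big)-inu$. Then $\Phi(0)=\Phi'(0)=0$, and
\[
\Phi(u)=n(e^{iu}-1-iu)+O(m)
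\]
on a complex disc about $0$ whose radius is an absolute constant. By Cauchy's estimates, $v:=-\Phi''(0)=n(1+O(\eps))$, and $|\Phi'''(u)|\le2n$ for $|u|\le\delta$. Here $\delta\le\frac15$ is a small absolute constant, less than half the angle between $w_0$ and the real axis. So Lem.~\ref{lem:laplace} applies to $\tau\mapsto\Phi(\delta\tau)$.

\smallskip
\textbf{Step 2 (Asymptotics of $A$).}
For $|z|\le n$ with $\Im z\ge0$, Eqns.~\eqref{eq:logder} and~\eqref{eq:low} give
\[
\log\Big|\frac{f(x+z)}{f(x+w)}\Big|\le\Re\big(\kappa(z-w)\big)+O(\sqrt\eps\,n).
\]
Deform the contour into the upper half of the circle $|z|=|w|$, together with two real segments of length $O(m)$. On the semicircle, the last bound gives $\Re\Phi(u)\le n(\cos u-1)+O(\sqrt\eps\,n)$. For small $\eps$, this is at most $-c_1n$ when $|u|\ge\delta$, with an absolute $c_1>0$. The same holds on the segments, where $|w/z|^n=e^{O(m)}$. Therefore
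\begin{equation}\label{eq:A}
A(x)=\frac{n!\,f(x+w)}{w^n\sqrt{2\pi v}}\big(1+O(n^{-1/2})\big).
\end{equation}
After an integration by parts, $A'(x)$ is the same integral with the extra factor $(n+1)/z$, plus exponentially small boundary terms. So the same argument gives
\[
\frac{A'(x)}{A(x)}=\frac{n+1}w+O(n^{-1/2})=\kappa+O(\eps).
\]

\textbf{Step 3 (Counting the zeros).}
Let $\phi$ be a continuous branch of $-\arg A$ on $[0,H]$. Then $f^{(n)}=2|A|\cos\phi$ and $\phi'=\pi+O(\eps)$. So the zeros are simple, their gaps are $1+O(\eps)$, and their number is $(\phi(H)-\phi(0))/\pi+O(1)$. By~\eqref{eq:A},
\[
\phi(H)-\phi(0)=-\Im\int_{w_0}^{w_0+H}\frac{f'}f(z)\,dz+O(n).
\]
Move the path of integration to the one that rises vertically to height $H$, crosses horizontally, and descends vertically. By~\eqref{eq:logder}, the integral is $\kappa H+O(m\log H)$. Hence $\phi(H)-\phi(0)=\pi H+O(n^2)$.
\end{proof}

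\begin{proof}[\textbf{Proof of Main Result~III}]
Choose $\eps$ small enough that the gaps in Prop.~\ref{prop:count} differ from $1$ by at most $\eta/2$. Note that $\log\gamma\sim L$ for $\gamma\in[T,2T]$. So for all $t\in[T+1,2T-1]$ outside a set of measure $O(Te^{-\eps n})$, the interval $[t,t+2\pi H/L]$ contains at least $H-O(n^2)$ zeros of $\Xi^{(n)}$ that are $\eta$-regular.

Integrate over $t$. Each zero is counted for a set of $t$ of measure at most $2\pi H/L$, so the number of $\eta$-regular zeros in $(T,2T]$ is at least
\[
\frac L{2\pi H}\cdot T\big(1-O(e^{-\eps n})\big)\big(H-O(n^2)\big)=\frac{T\log T}{2\pi}\big(1-O(n^2e^{-\eps n})\big).
\]
Summing over dyadic intervals and dividing by the total count (Z4) proves the result, with $c=\eps/2$.
\end{proof}

\end{document}
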